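\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qp}{\Q_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tA}{\widetilde{\mathcal{A}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\red}{\mathrm{red}}
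\newcommand{\perf}{\mathrm{perf}}
\newcommand{\loc}{\lambda_{\mathrm{oc}}}
\newcommand{\lcr}{\lambda_{\mathrm{cr}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\slo}{sl}

\begin{document}

\title[Equations for the reduced moduli stack]{Equations for the reduced moduli stack of local Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the reduced Emerton--Gee stack of $n$-dimensional mod~$p$ representations of the absolute Galois group of a $p$-adic field~$K$ is locally a set-theoretic complete intersection, with no hypotheses on $p$, $K$, $n$ or the point. It follows that its perfection is Cohen--Macaulay, and that its components, which are labelled by Serre weights, are connected in codimension one at every point. The equations are Witt coordinates of an analogue of the Hitchin map.
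\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Singularities of moduli of Galois representations}
Let $K/\Qp$ be a finite extension and let $n\ge1$. Emerton and Gee~\cite{EG} constructed a formal algebraic stack $\cX$ whose $\overline{\F}_p$-points are the continuous representations $G_K\to\GL_n(\overline{\F}_p)$, and whose versal rings are Mazur's lifting rings. Most directions in these rings are purely formal. The algebraic families of mod~$p$ representations make up the reduced substack $\cX_{\red}$, which has pure dimension $[K:\Qp]n(n-1)/2$. Its components are labelled by Serre weights, and the way in which they meet is the geometry behind the weight part of Serre's conjecture and the Breuil--M\'ezard conjecture. For $n=2$ it is, apart from the generically tr\`es ramifi\'ee components, the stack $\mathcal Z$ of Caraiani, Emerton, Gee and Savitt~\cite{CEGS}.

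The construction of $\cX_{\red}$ provides no equations for it. Let $\F$ be a finite field of characteristic~$p$, let $\rbar:G_K\to\GL_n(\F)$ be continuous, let $R$ be its universal lifting $\F$-algebra, and let $I\subset R$ be the ideal of $\cX_{\red}$. Put
\[ N=[K:\Qp]\,n(n+1)/2. \]
This is the height of $I$, and our main result is that $N$ equations suffice (see Theorems~\ref{thm:equations} and~\ref{thm:cover} and Corollary~\ref{cor:regular}).

\begin{thm}\label{thm:main}
For every $p$, $K$, $n$ and $\rbar$, the ideal $I$ is the radical of the ideal generated by a regular sequence $f_1,\dots,f_N$ in $R$. The stack $\cX_{\red}$ has a smooth cover by schemes, each of which is the underlying reduced scheme of a local complete intersection over~$\F_p$.
\end{thm}

So $\cX_{\red}$ has all the topological properties of a complete intersection. In Section~\ref{subsec:consequences} we deduce the following.

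\begin{cor}\label{cor:main}\leavevmode
\begin{enumerate}
\item The perfection of $R/I$ is Cohen--Macaulay, that is, $H^i_{\fm}((R/I)_{\perf})=0$ for $i<\dim R/I$. Moreover $H^i_I(R)=0$ for $i\ne N$.
\item For $\ell\neq p$, the complex $\Q_\ell[\dim\cX_{\red}]$ on $\cX_{\red}$ is perverse.
\item Any two components of $\cX_{\red}$ through $\rbar$ are joined by a chain of components through $\rbar$, in which consecutive members meet in codimension one at~$\rbar$.
\item For every lift of $\rbar$ to a complete local Noetherian $\F$-algebra $A$ with residue field $\F$, we have $\dim A\le \dim A/IA+N$.
\end{enumerate}
\end{cor}

Part (3) says that the geometric Serre weights of any $\rbar$ form a connected graph. Part (4) needs no smoothness hypothesis on $R$. It turns finiteness statements for global deformation rings, of the kind used in~\cite{EGPZ}, into dimension bounds for rings with no condition at~$p$.

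Earlier work on the singularities of $\cX_{\red}$ goes through Breuil--Kisin modules and local models. For $n=2$, the paper~\cite{CEGS} shows that certain resolutions of $\mathcal Z$ are Cohen--Macaulay. For $n=2$ and $K$ unramified, the individual components and the tame potentially Barsotti--Tate deformation rings are studied in~\cite{GKKSW,KS,LMM}, and codimension one intersections for $n=2$ are studied in~\cite{Kan}. In higher dimension there are the local models of~\cite{LLHLM} in generic situations, and the resolutions of~\cite{BLL} for $n=3$. We know of no earlier result on the local structure of $\cX_{\red}$ at an arbitrary point for general $n$, beyond its equidimensionality. The ambient ring $R$ is a complete intersection by a theorem of B\"ockle, Iyengar and Pa\v{s}k\=unas~\cite{BIP}. We do not use that theorem, and obtain another proof of it along the way.

Our result is set-theoretic. We do not prove that $\cX_{\red}$ itself is Cohen--Macaulay, and we say nothing about its individual components.

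\subsection{The equations}
The model for the argument is the moduli space of flat connections on a curve in characteristic $p$. There the characteristic polynomial of the $p$-curvature defines a Hitchin map, whose zero fibre is the locus of nilpotent connections~\cite{LP}. We construct elements
\[ h_i\in \bigl(B^+(R)\otimes_{\Qp}K\bigr)^{\varphi=p^i},\qquad 1\le i\le n, \]
where $B^+(R)$ is a completion of $W(R_{\perf})[1/p]$. They are the coefficients of a characteristic $p$ version of the polynomial of Sen~\cite{Sen}. One can think of $h_i$ as a section of $\cO(i)$ on a Fargues--Fontaine curve, so that $(h_i)$ is a point of a Hitchin base of dimension~$N$ (such bases are studied in~\cite{Fong}). For $K=\Qp$ and $n=1$, the element $h_1$ is the logarithm of the Teichm\"uller lift of a value of the universal character.

The main estimate, Theorem~\ref{thm:estimate}, says that along every arc in $\Spec R$ the $h_i$ vanish to an order comparable to that of $I$, uniformly in the arc. The $h_i$ are not functions on $\Spec R$, but the equation $\varphi=p^i$ makes their Newton polygons periodic. Because of this, $i$ consecutive Witt coordinates of an approximation to $h_i$ detect whether $h_i$ vanishes. These coordinates are the $f_j$. Both the uniformity and the fact that the approximation is $I$-adic are needed for this step.

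Several ingredients adapt known methods. Overconvergence is proved as in Cherbonnier--Colmez~\cite{CC98}; a $p$-adic version for families is due to Porat~\cite{Por}. The construction of the $h_i$ is a matrix form of Coleman's norm operator and of Dwork's congruences. The main estimate uses Frobenius descent and spectral bounds modelled on those of Christol--Dwork~\cite{CD} and Dwork--Robba~\cite{DR} for $p$-adic differential equations. Related growth conditions on $\Gamma$-actions in characteristic $p$ appear in~\cite{BR}, and an infinitesimal character is used to produce equations modulo $p$ in~\cite{Sor}.

\subsection{Notation and conventions}\label{subsec:notation}

\subsubsection*{Valuations}
A \emph{valuation} on a ring is a function $w$ to $\mathbf R\cup\{\infty\}$ with $w(x-y)\ge\min(w(x),w(y))$ and $w(xy)\ge w(x)+w(y)$. It need not be multiplicative. The valuation of a matrix is the minimum of those of its entries, and the valuation of an additive operator $f$ is $\inf_y(w(f(y))-w(y))$. Tensor products carry the tensor product valuation, with finite fields trivially valued. The letter $C$ denotes a constant, which may change from line to line.

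\subsubsection*{The cyclotomic tower}
Let $\Gamma=\Gal(K(\mu_{p^\infty})/K)$, with cyclotomic character~$\chi$. The field of norms $E=k'((u))$ is a subfield of $\mathbf C_p^\flat$, finite and separable over $\F_p((T))$, where $\sigma(1+T)=(1+T)^{\chi(\sigma)}$ for $\sigma\in\Gamma$. We have $E=\bigoplus_{a=0}^{p-1}(1+T)^a\varphi(E)$. (The book~\cite{EG} uses the cyclotomic $\Z_p$-extension, which gives the same stack by Galois descent.)

Fix a large integer $\nu\ge2$, and $\gamma\in\Gamma$ with $\chi(\gamma)=1+p^\nu$. Put $\delta=\gamma-1$ and $K_m=K(\mu_{p^{m+\nu}})$. We take $\nu$ large enough that each $K_m/K_0$ is totally ramified. Normalise the valuation of $\mathbf C_p^\flat$ by $\val(T)=p^{1-\nu}/(p-1)$, and put
\[ \mu_0=p/(p-1),\qquad T_m=\delta^{p^m}(T)/(1+T). \]
Then $\val(T_m)=p^m\mu_0$. For $\sigma$ near $1$ we have $\val(\sigma T-T)=\val(\sigma u-u)+\val(dT/du)$, and $\val(u\,dT/du)$ tends to $0$ as $\nu\to\infty$. So we may assume that
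\begin{equation}\label{eq:base}
\val\bigl(\delta^{p^m}(u)/u\bigr)\ge p^m\mu_0-1\qquad(m\ge0).
\end{equation}
By~\cite[\S3.1]{Tate} there are constants $C$ and $c_0>0$ such that
\begin{equation}\label{eq:tate}
v_p(\Tr_{K_m/K_0}y)\ge v_p(y)+m-C,\qquad v_p(\gamma^{p^m}z-z)\ge v_p(z)+c_0
\end{equation}
for all $m$, all $y\in K_m$ and all $z\in K_{m+1}$. For a square matrix $U$ over a ring with an action of $\gamma$, we write $U^{(\ell)}=U\gamma(U)\cdots\gamma^{\ell-1}(U)$.

\subsubsection*{Coefficients}
For an $\F_p$-algebra $A$ put $E_A=(A\otimes_{\F_p}k')((u))$, with the $A$-linear actions of $\varphi$ and $\Gamma$, and with the $u$-adic valuation $\val$ extending that of~$E$. If $A$ has a valuation $v$ and $\lambda>0$, let $\cA_\lambda(A)$ be the completion of $(A\otimes k')[u^{\pm1}]$ for
\[ w_\lambda\Bigl(\sum a_ju^j\Bigr)=\inf_j\bigl(\lambda v(a_j)+j\val(u)\bigr). \]
The group $\Gamma$ acts isometrically, and $\varphi:\cA_\lambda(A)\to\cA_{p\lambda}(A)$ multiplies valuations by~$p$. By~\eqref{eq:base}, the operator $\delta^{p^m}$ has valuation at least $p^m\mu_0-1$ on $\cA_\lambda(A)$. We write $D(W)$ for the \'etale $(\varphi,\Gamma)$-module of a representation $W$, and $\psi$ for the usual left inverse of~$\varphi$.

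\section{$(\varphi,\Gamma)$-modules near the reduced substack}\label{sec:near}

In this section we relate the ideal $I$ to the poles of $(\varphi,\Gamma)$-modules. In Section~\ref{subsec:oc} we show that the universal module has poles of order $O(k)$ modulo $I^k$. In Section~\ref{subsec:bounded} we show conversely that a fixed bound on the poles forces a fixed power of $I$ to vanish.

\subsection{The universal module}\label{subsec:universal}
By \cite[Thm.~1.2.1]{EG}, $\cX$ is a Noetherian formal algebraic stack, and $\cX_{\red}$ is of finite type over $\F_p$ and of pure dimension $[K:\Qp]n(n-1)/2$. By \cite[Prop.~3.6.3]{EG}, the morphism $\Spf R\to\cX_{\F}$ is versal, and two points of $\Spf R$ have isomorphic images exactly when they differ by a change of basis. The ideal $I$ is defined by $\Spf R\times_{\cX}\cX_{\red}=\Spf R/I$. So $R/I$ is a versal ring of $\cX_{\red}$. It is therefore reduced and equidimensional, with
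\begin{equation}\label{eq:dim}
\dim R/I=n^2+[K:\Qp]\,n(n-1)/2 .
\end{equation}

The $k$th power of the ideal of $\cX_{\red}$ cuts out an algebraic stack of finite type in~$\cX_\F$. Formal objects of algebraic stacks are effective, uniquely up to unique isomorphism \cite[Tag 07X8]{Stacks}. Hence the universal lifting $V_R$ gives a compatible system of projective \'etale $(\varphi,\Gamma)$-modules over the rings $E_{R/I^k}$. Their limit $D_R$ is a projective module over $\widehat E=\varprojlim_kE_{R/I^k}$. We do not know that it is free. We give $R$ the $I$-adic valuation $\ord_I$, so that $\cA_\lambda(R)\subset\widehat E$.

\begin{defn}
An \emph{arc} is a local $\F$-algebra homomorphism $x:R\to\cO_L=\F'[[t]]$, with $\F'/\F$ finite, together with a positive rational multiple $v$ of $\ord_t$ such that $v(x(I))\ge1$. It is \emph{normalised} if $v(x(I))=1$. We write $V_x=V_R\otimes_R\cO_L$.
\end{defn}

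The punctured spectrum of $R$ is Jacobson. So an element of $R$ lies in the radical of a proper ideal $J$ if and only if it is killed by every arc which kills $J$.

\subsection{Overconvergence}\label{subsec:oc}
Let $A$ be a Noetherian $\F$-algebra, and let $\cM$ be a projective \'etale $(\varphi,\Gamma)$-module over $E_A$, realised as a direct summand of $E_A^r$. For a finitely generated $A$-module $Q$ and $y\in\cM\otimes_AQ\subset (Q\otimes k')((u))^r$, put $\pol(y)=-\val(y)$.

\begin{lem}\label{lem:linear}
There is a constant $C$, independent of $Q$, with the following property. If $y,z\in\cM\otimes Q$ and $\pol(\delta y-(\varphi-1)z)\le a$ with $a\ge0$, then there is $g\in\cM\otimes Q$ with
\[ \pol(y-(\varphi-1)g)\le a+C,\qquad \pol(z-\delta g)\le a/p+C. \]
\end{lem}

\begin{proof}
The operators are given by fixed matrices over $E_A$, so we have $\pol(\varphi y)\le p\pol(y)+C$, $\pol(\psi y)\le\pol(y)/p+C$ and $\pol(\gamma y)\le\pol(y)+C$, uniformly in $Q$. We claim that also
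\begin{equation}\label{eq:psi0}
\pol(y)\le\pol(\delta y)+C\qquad\text{if }\psi(y)=0.
\end{equation}
By continuity of the $\Gamma$-action, we can fix $m$ such that $\delta^{p^m}$ has valuation greater than $\val(T)$ on every $\cM\otimes Q$. Put $j=m+\nu$ and write $\chi(\gamma)^{p^m}=1+p^j\eta$. An element of $\ker\psi$ is uniquely $y=\sum(1+T)^i\varphi^j(y_i)$, summed over $0<i<p^j$ prime to $p$, and $\pol(y)$ differs from $p^j\max\pol(y_i)$ by a bounded amount. The operator $\delta^{p^m}$ replaces $y_i$ by
\[ ((1+T)^{i\eta}-1)y_i+(1+T)^{i\eta}\delta^{p^m}y_i, \]
which has valuation exactly $\val(y_i)+\val(T)$. This proves~\eqref{eq:psi0} for $\delta^{p^m}$, and hence for $\delta$.

Now take $g=\sum_{i=1}^s\psi^i(y)$, with $s$ so large that $\pol(\psi^sy)\le C$. Put $y'=y-(\varphi-1)g$ and $z'=z-\delta g$. Then
\[ y'=\psi^s(y)+\sum_{i=0}^{s-1}(1-\varphi\psi)\psi^i(y), \]
and the sum lies in $\ker\psi$. We still have $\pol(\delta y'-(\varphi-1)z')\le a$. Applying $\psi$ gives $\pol((1-\psi)z')\le a/p+C$, so $\pol(z')\le a/p+C$. Then $\pol(\delta y')\le a+C$, and~\eqref{eq:psi0} gives $\pol(y')\le a+C$.
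\end{proof}

Write $D_R=e\widehat E^r$ for an idempotent matrix $e$. Then $\varphi$ and $\gamma$ act on column vectors by $f\mapsto\Phi\varphi(f)$ and $f\mapsto U\gamma(f)$, where $\Phi=e\Phi\varphi(e)$ and $U=eU\gamma(e)$. As $D_R$ is \'etale, there is a unique $\Phi'=\varphi(e)\Phi'e$ with $\Phi\Phi'=e$ and $\Phi'\Phi=\varphi(e)$.

\begin{prop}\label{prop:oc}
There are $\lambda_0>0$ and a presentation of $D_R$ for which $e,\Phi,\Phi'$ and $U$ have entries in $\cA_{\lambda_0}(R)$.
\end{prop}

\begin{proof}
Choose an idempotent presenting $D_R/I$, and lift it to a matrix $e'$ over~$E_R$. The usual series lifting idempotents is a power series in $e'^2-e'$, which has coefficients in $I$ and a pole of finite order. So it gives an idempotent $e$ over some $\cA_\kappa(R)$, and $D_R\cong e\widehat E^r$. Choose matrices $\Phi_0=e\Phi_0\varphi(e)$ and $U_0=eU_0\gamma(e)$ over some $\cA_\kappa(R)$ which agree with $\Phi$ and $U$ modulo $I$. We enlarge $\kappa$ so that the finitely many fixed matrices used below all lie over $\cA_\kappa(R)$. Modulo $I^{k+1}$, a product of boundedly many of them has pole order at most $\kappa k+C$.

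Let $c$ be large, and let $\lambda\ge\kappa+2c$. The constants $C$ below do not depend on $c$, $\lambda$ or $k$. We construct matrices $y_j,z_j$ over $E_R$ with coefficients in $I^j$, satisfying
\[ \pol(y_j)\le p(\lambda j-c),\qquad\pol(z_j)\le\lambda j-c, \]
such that, after a change of presentation, $\Phi$ and $U$ agree modulo $I^k$ with
\[ \Phi_k=\Phi_0+\sum_{1\le j<k}ey_j\varphi(e),\qquad U_k=U_0+\sum_{1\le j<k}ez_j\gamma(e). \]

Suppose this done for some $k\ge1$. The matrix $\Omega=\Phi_k\varphi(U_k)-U_k\gamma(\Phi_k)$ vanishes modulo $I^k$. Expand it modulo $I^{k+1}$. A term involving none of the $y_j,z_j$ has pole order at most $\kappa k+C$. A term involving one, of index $j<k$, has pole order at most $p(\lambda j-c)+\kappa(k-j)+C$. A term involving two, of indices with $i+j\le k$, has pole order at most $p\lambda(i+j)-2pc+\kappa(k-i-j)+C$. In each case this is at most $p\lambda k-2pc+C$.

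Put $\cM=\End(D_R/I)$ and $Q=I^k/I^{k+1}$. Modulo $I^{k+1}$, write $\Phi=\Phi_k+y\Phi_0$ and $U=U_k+zU_0$ with $y,z\in\cM\otimes Q$. The relation $\Phi\varphi(U)=U\gamma(\Phi)$ becomes
\[ \Omega=(\delta y-(\varphi-1)z)\,\Phi_0\varphi(U_0). \]
Changing the presentation by a lift of $1-g$ replaces $(y,z)$ by $(y-(\varphi-1)g,\,z-\delta g)$. By Lemma~\ref{lem:linear} we can thus arrange that $\pol(y\Phi_0)\le p\lambda k-2pc+C$ and $\pol(zU_0)\le\lambda k-2c+C$. If $c\ge C$, lifts of these matrices serve as $y_k$ and $z_k$.

The changes of presentation converge $I$-adically. In the limit, $\Phi$ and $U$ have entries in $\cA_{\lambda'}(R)$ for all $\lambda'>p\lambda$. For large $\lambda'$ the same holds for $\Phi'$, as one sees by lifting $\Phi'$ modulo $I$ and summing a geometric series.
\end{proof}

\subsection{Bounded representations}\label{subsec:bounded}
For a finite $\F_p[G_K]$-module $W$, let $D^+(W)$ be the $k'[[u]]$-lattice $D(W)\cap(W\otimes\cO_{\mathbf C_p^\flat})$ in $D(W)$.

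\begin{defn}
Let $c\ge1$ be an integer. We say that $W$ is \emph{$c$-bounded} if $D(W)$ contains a $k'[[u]]$-lattice $M$ with
\[ u^cM\subset k'[[u]]\cdot\varphi(M)\subset M,\qquad \delta^{p^c}(M)\subset uM. \]
\end{defn}

This property passes to direct sums, quotients and submodules: take the sum, image or intersection of lattices, using in the last case that $\varphi$ is flat on $k'[[u]]$. For any $M$ as in the definition,
\begin{equation}\label{eq:sandwich}
u^cD^+(W)\subset M\subset D^+(W).
\end{equation}
The second inclusion holds because $M$ is bounded and $\varphi$-stable. For the first, note that $\varphi(y)\in u^{-a}M$ implies $y\in u^{-\lfloor(a+c)/p\rfloor}M$, and that the iterates $\varphi^j(y)$ of an element of $D^+(W)$ are bounded.

\begin{prop}\label{prop:bounded}
For each $c$ there is an integer $s\ge 1$ with the following property. If $x$ is an arc, $\fa\subset\cO_L$ is a nonzero ideal, and $V_x/\fa$ is $c$-bounded, then $x(I^s)\subset\fa$.
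\end{prop}

\begin{proof}
Let $J$ be the intersection of the open ideals $\mathfrak b\subset R$ for which $V_R/\mathfrak b$ is $c$-bounded. If $V_x/\fa$ is $c$-bounded, then so is its submodule $V_R/x^{-1}(\fa)$, and so $x(J)\subset\fa$. It is therefore enough to show that every arc $x$ which kills $J$ also kills $I$.

By compactness and the stability properties above, each $V_x/t^k$ is $c$-bounded. Let $M_k$ be a lattice as in the definition, put $D_k^+=D^+(V_x/t^k)$, and let $D^+=\varprojlim D^+_k$. By~\eqref{eq:sandwich}, applied to the image of $M_k$, the image of $D_k^+$ in $D_1^+$ contains $u^cD_1^+$. By compactness the same holds for the image of $D^+$. The module $D^+$ is $t$-adically complete and $t$-torsion free, and $D^+/t$ injects into $D_1^+$. So $D^+$ is finite free over $k'[[t,u]]$, and $D^+[1/u]$ is a projective $E_{\cO_L}$-module whose reduction modulo $t^k$ is $D(V_x/t^k)$.

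It is stable under $\varphi$ and $\Gamma$. By~\eqref{eq:sandwich} we have
\[ u^{2c}D_k^+\subset\bigoplus_{i<p}u^i\varphi(D_k^+),\qquad \delta^{p^{c+j}}D_k^+\subset u^{p^j-c}D_k^+ \]
for all $j$ and $k$. The same inclusions then hold for $D^+$. Thus $D^+[1/u]$ is \'etale, and $\Gamma$ acts continuously for the $u$-adic topology. It defines a morphism $\Spec\cO_L\to\cX$ extending $\Spf\cO_L\to\cX$. Since $\cO_L$ is reduced, this morphism factors through $\cX_{\red}$, and so $x(I)=0$.
\end{proof}

\section{Sen polynomials in characteristic $p$}\label{sec:sen}

We now attach characteristic zero invariants to a $\gamma$-semilinear operator in characteristic $p$. We lift its matrix arbitrarily, evaluate at a $p$-power root of unity, and take traces. The choice of lift disappears in the limit.

\subsection{Period rings}\label{subsec:period}
Let $S$ be a perfect $\F_p$-algebra with a valuation $v$ such that $v(a^p)=pv(a)$. Let $W^b(S)$ be the ring of Witt vectors with bounded Teichm\"uller coordinates. The formula
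\[ w_\lambda\Bigl(\sum p^k[a_k]\Bigr)=\inf_k(k+\lambda v(a_k)) \]
defines a valuation on $W^b(S)[1/p]$ \cite[\S5.1]{KL}, and we write $B_\lambda(S)$ for the separated completion. Frobenius is an isometry $\varphi_S:B_{p\lambda}(S)\to B_\lambda(S)$. If $v\ge0$ there are maps $B_\lambda(S)\to B_{\lambda'}(S)$ for $\lambda\le\lambda'$, and we write $B^+(S)$ for the inverse limit. For a ring which is not perfect, we use the same notation for the rings attached to its perfection.

We recall the structure of the overconvergent subring of Fontaine's ring $\mathbf A_K$, from \cite[\S7]{Col} and \cite[\S III.2]{CC99}. There is a lift $\tu\in\mathbf A_K$ of $u$ with the following properties. For large $b$, the ring $\Lambda_b=\mathbf A_K^{(0,1/bp^\nu]}$ is the completion of $W(k')[\tu^{\pm1}]$ for the valuation $\min_j(b\,v_p(a_j)+j\val(u))$. The group $\Gamma$ acts on it isometrically, and $\varphi:\Lambda_b\to\Lambda_{pb}$ multiplies valuations by $p$. For $p^m\ge b$, the map $\theta_m=\theta\circ\varphi^{-m-\nu}$ is a $\Gamma$-equivariant homomorphism $\Lambda_b\to K_m$, with $\theta_{m+1}\circ\varphi=\theta_m$ and $v_p(\theta_m\tu)=\val(u)/p^m$.

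Let $\tA_{\lambda,b}$ be the completion of $W^b(S\otimes k')[\tu^{\pm1}]$ for
\[ \omega_b\Bigl(\sum_{k,j}p^k[a_{kj}]\tu^j\Bigr)=\inf_{k,j}\bigl(bk+\lambda v(a_{kj})+j\val(u)\bigr). \]
It contains $\Lambda_b$, and its reduction modulo $p$ is $\cA_\lambda(S)$. The \emph{standard lift} of $\sum a_ju^j$ is $\sum[a_j]\tu^j$. Every $y\in\tA_{\lambda,b}$ is the standard lift of its reduction $\bar y$ plus an element $pz$ with $\omega_b(pz)\ge\omega_b(y)$. In particular $\omega_b(y)\to w_\lambda(\bar y)$ as $b\to\infty$. We enlarge $b$ freely.

The actions of $\Gamma$ and $\varphi$ extend $W^b(S)$-linearly. The map $F=\varphi_S\varphi:\tA_{\lambda,b}\to\tA_{\lambda,pb}$ lifts the $p$th power map. For $p^m\ge b$, the map $\varphi_S^{-m}\otimes\theta_m$ extends to a $\Gamma$-equivariant homomorphism $\vartheta_m:\tA_{\lambda,b}\to B_\lambda(S)\otimes_{\Qp}K_m$, and
\begin{equation}\label{eq:theta}
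w_\lambda(\vartheta_my)\ge\omega_b(y)/p^m,\qquad\vartheta_{m+1}F=\vartheta_m,\qquad\varphi_S\vartheta_{m+1}\varphi=\vartheta_m .
\end{equation}

\subsection{Traces}

\begin{lem}\label{lem:words}
Let $A,A'$ be square matrices over $B_\lambda(S)\otimes K_m$ of valuation at least $-C/p^m$, with $w_\lambda(A'-A)\ge c>0$, and let $\ell=kp^m$. Then
\[ w_\lambda\bigl(\tr A'^{(\ell)}-\tr A^{(\ell)}\bigr)\ge m-C', \]
where $C'$ depends only on $C$, $c$, $k$ and the tower.
\end{lem}

\begin{proof}
Put $B=A'-A$. The difference is a sum of terms $\tr\prod_{j<\ell}\gamma^j(A_j)$, over the words $(A_j)_{j\in\Z/\ell}$ in the letters $A,B$ which contain $B$. As $\gamma^\ell$ acts trivially, rotating a word applies $\gamma$ to its term. Suppose that a word has stabiliser of order $s$ and term $y$. The word contains at least $s$ letters $B$, so $w_\lambda(y)\ge cs-kC$. The sum over its orbit is $(k/s)\Tr_{K_m/K_0}(y)$. Now use~\eqref{eq:tate}, and the fact that $cs-v_p(s)$ is bounded below.
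\end{proof}

\begin{prop}\label{prop:traces}
Let $U$ be a square matrix over $\cA_\lambda(S)$, with a lift $\tU$ to $\tA_{\lambda,b}$. For $k\ge1$, the limit
\[ \tau_k(U)=\lim_{m\to\infty}\tr\vartheta_m\bigl(\tU^{(kp^m)}\bigr)\in B_\lambda(S)\otimes K_0 \]
exists and is independent of the lift. It is functorial in $S$, and has the following properties.
\begin{enumerate}
\item $\tau_k(AB)=\tau_k(B\gamma(A))$ for rectangular matrices $A$ and $B$.
\item $\tau_k(\sigma U)=\sigma\tau_k(U)$ for $\sigma\in\Gamma$, and $\varphi_S\tau_k(\varphi U)=\tau_{pk}(U)$.
\item The characteristic polynomials of $\vartheta_m(\tU^{(p^m)})-1$ converge to a monic polynomial. Writing its roots formally as $y_j$, we have $\tau_k(U)=\sum_j(1+y_j)^k$ for all $k$.
\end{enumerate}
\end{prop}

\begin{proof}
Each trace is $\gamma$-invariant, so it lies in $B_\lambda(S)\otimes K_0$. Independence of the lift follows from Lemma~\ref{lem:words} and~\eqref{eq:theta}.

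For convergence, put $\ell=kp^m$ and $A=\vartheta_{m+1}(\tU)$. Expand $\tr A^{(p\ell)}$ as the sum of the monomials $\prod_j\gamma^j(A_{i_ji_{j+1}})$ over all sequences $(i_j)_{j\in\Z/p\ell}$. A sequence which does not have period $\ell$ has stabiliser of order prime to $p$. By~\eqref{eq:tate}, its orbit contributes a term of valuation at least $m-C$. The sequences of period $\ell$ contribute $\tr A'^{(\ell)}$, where $A'$ is obtained by applying $a\mapsto\prod_{i<p}\gamma^{i\ell}(a)$ to each entry of $A$.

Let $y$ be an entry of $\tU$. By~\eqref{eq:tate}, the corresponding entry of $A'$ agrees with $\vartheta_{m+1}(y^p)$ up to valuation $c_0-C/p^m$. Since $y^p-F(y)$ is divisible by $p$, this in turn agrees with $\vartheta_m(y)$ up to valuation $1-C/p^m$. If $p\nmid k$, then $A'$ is defined over $B_\lambda(S)\otimes K_m$, and we apply Lemma~\ref{lem:words} over $K_m$. If $p\mid k$, we apply it over $K_{m+1}$. In both cases, for large $m$, consecutive terms of the sequence differ by an element of valuation at least $m-C$.

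For (1), lift $A$ and $B$ and use the cyclicity of the trace. Part (2) follows from the equivariance of $\vartheta_m$ and from~\eqref{eq:theta}. Part (3) follows from Newton's identities, since $\vartheta_m(\tU^{(kp^m)})=\vartheta_m(\tU^{(p^m)})^k$.
\end{proof}

For a monic polynomial $P=Z^n+\sum q_iZ^{n-i}$ over $B_\lambda(S)\otimes K_0$, define its \emph{slope} to be $\slo_\lambda(P)=\min_iw_\lambda(q_i)/i$. If $\slo_\lambda(P)>1/(p-1)$, we let $\log P$ be the polynomial whose formal roots are the $\log(1+y_j)$, where the $y_j$ are the formal roots of $P$. Its $i$th coefficient is a power series in the $q_j$, whose part of weight $k$ has coefficients of valuation at least $-(k-i)/(p-1)$. The same bound holds for the inverse series, defined by the exponential. So $\log P$ is well defined, and
\begin{equation}\label{eq:log}
\slo_\lambda(\log P)=\slo_\lambda(P).
\end{equation}

\section{Frobenius descent along an arc}\label{sec:arcs}

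Throughout this section we fix an arc $x:R\to\cO_L$, and put $V=V_x$. We study how far $D=\varprojlim D(V/t^k)$ overconverges. In Section~\ref{subsec:spectral} we show that the Sen polynomial computes the spectral radius of $\delta$. In Section~\ref{subsec:descent} we show that the radius of overconvergence can be improved, with uniform bounds, as long as this spectral radius is as small as possible.

\subsection{Frames}\label{subsec:frames}
Let $\cP=\varprojlim_k(\cO_L/t^k)\otimes_{\F_p}\mathbf C_p^\flat$. For $y=\sum t^ky_k\in\cP$, with $y_k\in\F'\otimes\mathbf C_p^\flat$, put
\[ w_\lambda(y)=\inf_k\bigl(\lambda v(t^k)+\val(y_k)\bigr)\in\mathbf R\cup\{\pm\infty\}. \]
We say that $y$ \emph{converges at $\lambda$} if the terms tend to $\infty$. If $w_\lambda(y)>-\infty$, then $y$ converges at every $\lambda'>\lambda$. The function $w_\lambda(y)$ of $\lambda$ is concave, nondecreasing and right continuous, and $w_{p\lambda}(\varphi y)=pw_\lambda(y)$.

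A basis of $V$ extends these notions to $D\subset V\otimes\cP$ and to the dual module $D^\vee$. The group $\Gamma$ preserves $w_\lambda$ on $D$ and $D^\vee$. Let $D^\lambda$ be the set of elements of $D$ which converge at $\lambda$. It is an $\cA_\lambda(\cO_L)$-module, and pairs with $(D^\vee)^\lambda$ into $\cA_\lambda(\cO_L)$.

\begin{defn}
A \emph{frame} is a finite family of pairs $(d_j,d_j^*)\in D\times D^\vee$ with $\sum d_j\otimes d_j^*=\mathrm{id}_V$. We let $X$ be the matrix over $\cP$ with columns $d_j$, and $Y$ the matrix with rows $d_j^*$, so that $XY=1$. The valuation $w_\lambda$ of the frame is $\min(w_\lambda(X),w_\lambda(Y))$. We let $\loc$ be the infimum of those $\lambda$ for which some frame has $w_\lambda>-\infty$.
\end{defn}

The presentation of Proposition~\ref{prop:oc} specialises to a frame with $YX=e$, $Y\gamma(X)=U$, $\varphi(X)=X\Phi$ and $\varphi(Y)=\Phi'Y$. Working modulo $t^k$, where all valuations are finite, we find
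\[ p\,w_{\lambda_0/p}(X)=w_{\lambda_0}(\varphi X)\ge w_{\lambda_0/p}(X)+w_{\lambda_0}(\Phi). \]
This bounds $w_{\lambda_0/p}(X)$ below independently of $k$, and the same argument applies to $Y$. So $\loc<\lambda_0$.

Let $\lambda>\loc$, and choose a frame which converges at $\lambda$. Each $d\in D^\lambda$ is $Xf$, where $f=Yd$ has entries in $\cA_\lambda(\cO_L)$. We have
\begin{equation}\label{eq:leibniz}
\delta^{p^m}(Xf)=\delta^{p^m}(X)\,\gamma^{p^m}(f)+X\,\delta^{p^m}(f).
\end{equation}
Let $w_\lambda(\delta^k)$ be the valuation of $\delta^k$ as an operator on $D^\lambda$. It is superadditive in $k$, and by~\eqref{eq:leibniz} we can define
\[ \mu(\lambda)=\min\Bigl(\mu_0,\lim_k\frac{w_\lambda(\delta^k)}{k}\Bigr)=\lim_m\min\Bigl(\mu_0,\frac{w_\lambda(\delta^{p^m}X)}{p^m}\Bigr). \]
Finally, let $\lcr$ be the infimum of those $\lambda>\loc$ with $\mu(\lambda)=\mu_0$.

\begin{lem}\label{lem:mu}\leavevmode
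\begin{enumerate}
\item The function $\mu$ is nondecreasing and continuous on $(\loc,\infty)$, and $\mu(p\lambda)=\min(\mu_0,p\mu(\lambda))$.
\item The modules $D$ and $D^\vee$ have the same function $\mu$.
\item There is $\lambda_1\ge\lambda_0$, independent of the arc, with $\lcr<\lambda_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The second formula shows that $\mu$ is nondecreasing and concave, hence continuous. Applying it to the frame $(\varphi X,\varphi Y)$ computes $\mu(p\lambda)$.

(2) We have $\langle\delta^{p^m}d^*,\gamma^{p^m}d_j\rangle=\delta^{p^m}\langle d^*,d_j\rangle-\langle d^*,\delta^{p^m}d_j\rangle$. Applying $\gamma^{p^m}$ to a frame gives a frame of the same valuation. So the function for $D^\vee$ is at least that for $D$, and the situation is symmetric.

(3) In the coordinates of Proposition~\ref{prop:oc}, the operator $\delta^{p^m}$ is
\[ f\mapsto(U^{(p^m)}-e)\gamma^{p^m}(f)+e(\gamma^{p^m}f-f). \]
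Modulo $I$, the matrix $U^{(p^m)}-e$ tends $u$-adically to $0$ as $m\to\infty$. Choosing first $m$ and then $\lambda$ large, this operator has valuation at least $1$ over $\cA_\lambda(R)$, and so also along every arc. Then $\mu(\lambda)\ge p^{-m}$, and we conclude by (1).
\end{proof}

Suppose now that $\lambda>\loc$ is irrational, and put $\cK=\cA_\lambda(L)$. This is a finite product of complete fields, one for each factor of $L\otimes k'$. Indeed, a nonzero element of a factor has a unique monomial of least valuation. Each factor is preserved by $\gamma$. Let $D_\lambda$ be the $\cK$-span of $D^\lambda$ in $V\otimes\cP_\lambda$, where $\cP_\lambda$ is the ring of two-sided series $\sum t^ky_k$ converging at $\lambda$. It is the image of the idempotent $YX$, so it is free of rank $n$. The valuation $w_\lambda$ is a $\gamma$-invariant norm on $D_\lambda$, and by~\eqref{eq:leibniz} we may compute $\mu(\lambda)$ on $D_\lambda$.

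\subsection{The spectral radius}\label{subsec:spectral}
For irrational $\lambda>\loc$, put $\tau_k=\tau_k(Y\gamma(X))$, using a frame which converges at $\lambda$. This is independent of the frame. Indeed, if $(X',Y')$ is another one, we apply Proposition~\ref{prop:traces}(1) to $A=YX'$ and $B=Y'\gamma(X)$. By the same argument, we may compute $\tau_k$ in $B_\lambda(L)\otimes K_0$ from the matrix of $\gamma$ in a basis of $D_\lambda$. The map $B_\lambda(\cO_L)\to B_\lambda(L)$ is an isometry. So by Proposition~\ref{prop:traces}(3), there is a unique monic polynomial $P_\lambda$ of degree $n$ over $B_\lambda(\cO_L)\otimes K_0$ whose formal roots satisfy $\sum_j(1+y_j)^k=\tau_k$ for all $k\ge1$.

Applying elements of $\Gamma$, or $\varphi$, to a frame gives another frame. By Proposition~\ref{prop:traces}(2), $P_\lambda$ therefore has coefficients in $B_\lambda(\cO_L)\otimes K$, and
\begin{equation}\label{eq:frobP}
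\text{the formal roots of }\varphi_S(P_{p\lambda})\text{ are the }(1+y_j)^p-1 .
\end{equation}

\begin{prop}\label{prop:spectral}
If $\lambda>\loc$ is irrational and $\mu(\lambda)>0$, then
\[ \min(\mu_0,\slo_\lambda(P_\lambda))=\mu(\lambda). \]
\end{prop}

\begin{proof}
Write $\mu=\mu(\lambda)$ and $\eta=1-\mu(1-1/p)$. Then $0\le\eta<1$, and $\eta>0$ exactly when $\mu<\mu_0$. Fix a basis of $D_\lambda$, and use it to measure valuations. In this proof $U\in\GL_n(\cK)$ is the matrix of $\gamma$ in this basis, and $\tU$ is a lift.

Let $0<\varepsilon<\mu$. For all large $m$, both the matrix $U^{(p^m)}-1$ and the operator $\delta^{p^m}$ on $\cK$ have valuation greater than $p^m(\mu-\varepsilon)$. Fix such an $m_0$. If $b$ is large, then $\tU^{(p^{m_0})}-1$ and $\gamma^{p^{m_0}}(\tu)/\tu-1$ have $\omega_b\ge p^{m_0}(\mu-\varepsilon)$. Hence so does the operator
\[ \Delta(f)=\tU^{(p^{m_0})}\gamma^{p^{m_0}}(f)-f \]
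on matrices over $\tA_{\lambda,b}$. For $m>m_0$ we have
\[ \tU^{(p^m)}-1=\sum_{k\ge1}\binom{p^{m-m_0}}{k}\Delta^k(1). \]
The last term $G=\Delta^{p^{m-m_0}}(1)$ lifts $U^{(p^m)}-1$, and $\omega_b(G)\ge p^m(\mu-\varepsilon)$. For any other term, write $v_p(k)=m-m_0-j$ with $j\ge1$. Its image under $\vartheta_m$ has valuation at least $j+(\mu-\varepsilon)/p^j\ge\mu-\varepsilon+\eta$. So $\vartheta_m(\tU^{(p^m)})-1$ has valuation at least $\mu-\varepsilon$. Letting $m\to\infty$ and then $\varepsilon\to0$ gives $\slo_\lambda(P_\lambda)\ge\mu$.

Suppose now that $\mu<\mu_0$, and take $n(n+1)\varepsilon<\eta$. Let $q_1,\dots,q_n\in\cK$ be the coefficients of the characteristic polynomial of $U^{(p^m)}-1$. We claim that for large $m$ there is an $i$ with
\begin{equation}\label{eq:big}
w_\lambda(q_i)\le ip^m(\mu+n\varepsilon).
\end{equation}
If not, the Cayley--Hamilton theorem shows that $(U^{(p^m)}-1)^n$ has valuation at least $p^m(n\mu+\varepsilon)$. The operator $\delta^{p^m}$ on $D_\lambda$ differs from multiplication by $U^{(p^m)}-1$ by an operator of valuation at least $p^m\mu_0-1\ge p^m(\mu+n\varepsilon)$. So $\delta^{np^m}$ has valuation at least $p^m(n\mu+\varepsilon)$. By superadditivity this contradicts the definition of $\mu$.

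The $i$th coefficient of the characteristic polynomial of $G$ is the standard lift $\tilde q_i$ of $q_i$, plus an element $pz$ with $\omega_b(pz)\ge ip^m(\mu-\varepsilon)$. We have $w_\lambda(\vartheta_m(pz))\ge i(\mu-\varepsilon)+1-b/p^m$. So for large $m$, the $i$th coefficient of the characteristic polynomial of $\vartheta_m(\tU^{(p^m)})-1$ agrees with $\vartheta_m(\tilde q_i)$ up to valuation $i(\mu-\varepsilon)+\eta$. On each factor of $\cK$, a nonzero $q_i$ has a unique monomial of least valuation, so $w_\lambda(\vartheta_m\tilde q_i)=w_\lambda(q_i)/p^m$. By~\eqref{eq:big} and the choice of $\varepsilon$, the $i$th coefficient therefore has valuation at most $i(\mu+n\varepsilon)$. Letting $m\to\infty$ and then $\varepsilon\to0$ gives $\slo_\lambda(P_\lambda)\le\mu$.
\end{proof}

\subsection{Descent}\label{subsec:descent}
Put $C_1=(pn-1)\mu_0$. The point of the next lemma is that this constant depends on neither $\lambda$ nor the arc.

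\begin{lem}\label{lem:DR}
If $\lambda>\lcr$ is irrational, then for all $d\in D_\lambda$ and $k\ge0$ we have
\[ w_\lambda(\delta^kd)\ge w_\lambda(d)+k\mu_0-C_1 . \]
\end{lem}

\begin{proof}
Let $\cK'\subset\cK$ be the closure of $(L\otimes k')[u^{\pm p}]$. By~\eqref{eq:base}, $\delta$ has valuation at least $p(\mu_0-1)=\mu_0$ on $\cK'$. We work with one factor of $\cK'$ at a time, so that $\cK'$ is a complete field and $D_\lambda$ has dimension $pn$ over it.

Let $\delta^ld=\sum_{i<l}q_i\delta^id$ be the shortest relation over $\cK'$, so that $l\le pn$. Let $s$ be the minimum of $\mu_0$ and the numbers $w_\lambda(q_i)/(l-i)$. On the span of the $\delta^id$, define a norm by
\[ w'\Bigl(\sum_{i<l}f_i\delta^id\Bigr)=\min_i(w_\lambda(f_i)+is). \]
The identity $\delta(fy)=\gamma(f)\delta(y)+\delta(f)y$ shows that $\delta$ has valuation at least $s$ for $w'$.

Suppose that $s<\mu_0$. Then $\delta$ induces a linear operator of degree $s$ on the associated graded module. This module is cyclic, generated by $d$, and by the choice of $s$ the operator is not nilpotent. So $w'(\delta^kd)=ks$ for all $k$. All norms on a finite-dimensional $\cK'$-vector space are equivalent, so this contradicts $\mu(\lambda)=\mu_0$.

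Thus $s=\mu_0$, and $\delta^kd=\sum_{i<l}f_i\delta^id$ with $w_\lambda(f_i)\ge(k-i)\mu_0$. Since $\gamma$ is an isometry, $w_\lambda(\delta^id)\ge w_\lambda(d)$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:descent}
Let $\lambda>\lcr$. If there is a frame with $w_\lambda\ge-C$, then there is a frame with $w_{\lambda/p}\ge-(C+(p-1)C_1)/p$.
\end{prop}

\begin{proof}
Each $d\in D$ is uniquely $\sum_{a=0}^{p-1}(1+T)^a\varphi(d_{(a)})$, with $d_{(a)}=\psi((1+T)^{-a}d)$. Define $\partial d=\sum_aa(1+T)^a\varphi(d_{(a)})$. We claim that $T_m^{-1}\delta^{p^m}d\to\partial d$ modulo each power of $t$. Indeed,
\[ \delta^{p^m}\bigl((1+T)^a\varphi(y)\bigr)=((1+T_m)^a-1)(1+T)^a\varphi(\gamma^{p^m}y)+(1+T)^a\varphi(\delta^{p^m}y). \]
Modulo $t^k$, any $y\in D$ is congruent to an element of $D^{\lambda'}$, for any irrational $\lambda'>\lambda$. So by Lemma~\ref{lem:DR}, the last term has valuation at least $p^{m+1}\mu_0-O(1)$ modulo $t^k$. As $\val(T_m)=p^m\mu_0$, the claim follows.

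Suppose that $w_\lambda(d)>-\infty$, and let $\lambda'>\lambda$ be irrational. Lemma~\ref{lem:DR} gives $w_{\lambda'}(T_m^{-1}\delta^{p^m}d)\ge w_\lambda(d)-C_1$. This bound passes to the limit, one power of $t$ at a time. Letting $\lambda'$ decrease to $\lambda$, we get $w_\lambda(\partial d)\ge w_\lambda(d)-C_1$. Now $(1+T)^a\varphi(d_{(a)})=(1-(\partial-a)^{p-1})d$, and so
\[ w_{\lambda/p}(d_{(a)})\ge\bigl(w_\lambda(d)-(p-1)C_1\bigr)/p . \]
By Lemma~\ref{lem:mu}(2), the same holds for $D^\vee$. Applying $\psi$ to $\mathrm{id}_V=\sum d_j\otimes d_j^*$ gives
\[ \mathrm{id}_V=\sum_{j}\sum_{a=0}^{p-1}\psi\bigl((1+T)^{-a}d_j\bigr)\otimes\psi\bigl((1+T)^ad_j^*\bigr), \]
and this is the required frame.
\end{proof}

\begin{cor}\label{cor:descent}
We have $\loc\le\lcr/p$. There is an integer $c$, depending only on $K$, $\nu$ and $n$, such that for $\lambda>\lcr$ irrational and $\fa=\{a\in\cO_L:\lambda v(a)\ge1\}$, the representation $V/\fa$ is $c$-bounded.
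\end{cor}

\begin{proof}
The first claim is immediate from Proposition~\ref{prop:descent}. For the second, choose $\lambda'\in(\lcr,\lambda)$ and a frame with $w_{\lambda'}\ge-C$. It has $w_{p^j\lambda'}\ge-C$ for all $j\ge0$. Applying Proposition~\ref{prop:descent} $j$ times, with $j$ large, gives a frame with $w_{\lambda'}\ge-C_1-1$. This frame converges at $\lambda$.

We now work modulo $\fa$, where $\val\ge w_\lambda-1$. The $d_j$ and $d_j^*$ then have $\val\ge-C_2$, with $C_2=C_1+2$. Choose $c_1$ with $\val(u^{c_1})\ge C_2$, and put $M=D^+(V/\fa)$. This lattice is stable under $\varphi$ and $\cO_L$, and it contains the $u^{c_1}d_j$. Any $y\in M$ equals $\sum\langle\varphi d_j^*,y\rangle\varphi(d_j)$, with coefficients of valuation at least $-pC_2$. So $u^{2pc_1}M\subset k'[[u]]\cdot\varphi(M)$.

We also have $y=Xf$ with $\val(f)\ge-C_2$. By~\eqref{eq:leibniz}, \eqref{eq:base} and Lemma~\ref{lem:DR}, it follows that $\val(\delta^{p^m}y)\ge p^m\mu_0-C_1-2C_2-1$. So $\delta^{p^m}M\subset uM$ once $m$ exceeds a bound independent of the arc and of $\lambda$.
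\end{proof}

\section{Local geometry of the reduced stack}\label{sec:geometry}

We can now prove our main results. In Section~\ref{subsec:hitchin} we assemble the Sen polynomials of all arcs into a single polynomial over $B^+(R)$, and compare it with $I$. In Section~\ref{subsec:equations} we extract the equations, and in Section~\ref{subsec:consequences} we deduce the statements of the introduction.

\subsection{The Hitchin map}\label{subsec:hitchin}
For $a\in R_{\perf}$, let $v(a)$ be the infimum of $v(x(a))$ over all arcs. This valuation satisfies $v(a^p)=pv(a)$, and $v\ge\ord_I$ on $R$. We use it to define $B_\lambda(R)$ and $B^+(R)$. The valuation $w_\lambda$ of an element of $B_\lambda(R)\otimes K_0$ is then the infimum of the valuations of its specialisations along arcs. In particular, identities can be checked along arcs.

Take $\lambda_1$ in Lemma~\ref{lem:mu}(3) to be irrational, and let $U$ be as in Proposition~\ref{prop:oc}. Let $P$ be the monic polynomial of degree $n$ over $B_{\lambda_1}(R)\otimes K_0$ whose formal roots satisfy $\sum_j(1+y_j)^k=\tau_k(U)$ for $1\le k\le n$. Along each arc it specialises to $P_{\lambda_1}$. So it has coefficients in $B_{\lambda_1}(R)\otimes K$, and it has slope at least $\mu_0$ by Proposition~\ref{prop:spectral}. Put
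\[ h=\log P=Z^n+h_1Z^{n-1}+\dots+h_n . \]
By~\eqref{eq:frobP}, applying $\varphi_S$ to the image of $h_i$ in $B_{p\lambda_1}(R)\otimes K$ gives $p^ih_i$. The elements $p^{-ij}\varphi_S^j(h_i)\in B_{\lambda_1/p^j}(R)\otimes K$ are therefore compatible, and define
\[ h_i\in\bigl(B^+(R)\otimes K\bigr)^{\varphi_S=p^i}. \]
We write $h(x)$ for the specialisation of $h$ along an arc $x$. Suppose that $\lambda>\loc$ is irrational, and that $\mu(\lambda)>1/(p-1)$. Then $\log P_\lambda$ is defined, by Proposition~\ref{prop:spectral}, and
\begin{equation}\label{eq:agree}
h(x)=\log P_\lambda\quad\text{over }B_\lambda(\cO_L)\otimes K .
\end{equation}
Indeed, this holds with $p^j\lambda$ in place of $\lambda$ for large $j$, and by~\eqref{eq:frobP} the two sides behave in the same way under Frobenius.

\begin{thm}\label{thm:estimate}
There is $\lambda_2>0$ such that every normalised arc $x$ satisfies
\[ \slo_{\lambda_2}(h(x))<\mu_0\le\slo_{\lambda_1}(h(x)). \]
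\end{thm}

\begin{proof}
The second inequality holds by~\eqref{eq:log}. Let $c$ be as in Corollary~\ref{cor:descent}, and let $s$ be the corresponding integer of Proposition~\ref{prop:bounded}. For irrational $\lambda>\lcr$, these two results give $\lambda v(x(I^s))\ge1$. As $x$ is normalised, it follows that $\lcr\ge1/s$.

In particular $\lcr>0$, so $\loc<\lcr$ by Corollary~\ref{cor:descent}. The function $\mu$ is therefore continuous at $\lcr$. It takes the value $\mu_0$ there, and smaller values to the left. So $1/(p-1)<\mu(\lambda)<\mu_0$ for irrational $\lambda$ slightly less than $\lcr$. For such $\lambda$ we have $\slo_\lambda(h(x))=\mu(\lambda)<\mu_0$, by~\eqref{eq:agree}, \eqref{eq:log} and Proposition~\ref{prop:spectral}. The slope is nondecreasing in $\lambda$, so we may take $\lambda_2=1/(2s)$.
\end{proof}

\subsection{Equations}\label{subsec:equations}

\begin{thm}\label{thm:equations}
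There are $f_1,\dots,f_N\in R$ with $I=\sqrt{(f_1,\dots,f_N)}$.
\end{thm}

\begin{proof}
Choose a basis of $K$ over $\Qp$, and let $h_{i,l}\in B^+(R)^{\varphi_S=p^i}$ be the coordinates of $h_i$, for $1\le l\le[K:\Qp]$. By Theorem~\ref{thm:estimate} there is a constant $C$ such that each normalised arc $x$ has a pair $(i,l)$ with
\[ -C\le w_{\lambda_2}(h_{i,l}(x))\le C. \]
The lower bound holds simply because $h_{i,l}\in B_{\lambda_2}(R)$.

Fix such $x,i,l$, and put $g(\lambda)=w_\lambda(h_{i,l}(x))$. This function is nondecreasing, and
\[ g(p\lambda)=g(\lambda)+i . \]
So it is finite everywhere. Approximating $h_{i,l}(x)$ by Witt vectors, we see that on each compact interval $g$ is the minimum of finitely many functions $k+\beta\lambda$, with $k\in\Z$ and $\beta\ge0$. Choose an open subinterval of $[\lambda_2,p\lambda_2]$ on which $g(\lambda)=k+\beta\lambda$. By concavity, $\beta\lambda(1-1/p)\le g(\lambda)-g(\lambda/p)=i$ on it, so $|k|\le C+3i$. Scaling the interval by $p^j$ replaces $k$ by $k+ij$, and we can choose $j$, bounded independently of $x$, with $0\le k+ij<i$. We have shown that there are $0<\lambda_3<\lambda_4$ and $M\ge n$, independent of $x$, such that:
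\begin{itemize}
\item $g\le M$ on $[\lambda_3,\lambda_4]$; and
\item on some open subinterval of $[\lambda_3,\lambda_4]$, the function $g$ is affine, with constant term in $\{0,\dots,i-1\}$.
\end{itemize}

For every pair $(i,l)$, choose
\[ h'_{i,l}=\sum_{k\gg-\infty}p^k[a_{i,l,k}]\in W(R_{\perf})[1/p]\qquad\text{with}\qquad w_{\lambda_3}(h_{i,l}-h'_{i,l})>M . \]
The same inequality then holds for all $\lambda\ge\lambda_3$. We consider the elements $a_{i,l,k}$ with $0\le k<i$. There are $[K:\Qp](1+\dots+n)=N$ of them.

These elements vanish on $V(I)$. Indeed, $w_{p\lambda}(h_{i,l})=w_\lambda(h_{i,l})+i$, so $w_\lambda(h'_{i,l})>M$ for large $\lambda$. This forces $v(a_{i,l,k})>0$ for $k\le M$. On an arc which kills $I$ we may scale the valuation down as far as we like, so such an arc kills $a_{i,l,k}$.

Conversely, an arc which does not kill $I$ can be normalised. With $(i,l)$ and $g$ as above, we have $g(\lambda)=\min_k(k+\lambda v(x(a_{i,l,k})))$ on $[\lambda_3,\lambda_4]$. On some open subinterval this is affine with constant term $k\in\{0,\dots,i-1\}$, and so $x(a_{i,l,k})\ne0$.

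Choose $f_1,\dots,f_N\in R$ mapping to $p$-power powers of our $N$ elements of $R_{\perf}$. An arc kills the $f_j$ if and only if it kills $I$, and $I$ is radical. The theorem follows.
\end{proof}

\subsection{Consequences}\label{subsec:consequences}
Let $R^\square$ be the universal lifting $W(\F)$-algebra of $\rbar$, so that $R=R^\square/p$. The first two assertions below are a theorem of~\cite{BIP}.

\begin{cor}\label{cor:regular}
The ring $R^\square$ is flat over $W(\F)$, and $R$ is a complete intersection of dimension $n^2(1+[K:\Qp])$. The sequence $f_1,\dots,f_N$ is regular, and $R/(f_1,\dots,f_N)$ is a complete intersection.
\end{cor}

\begin{proof}
By obstruction theory and the local Euler characteristic formula~\cite{Maz}, we have $R^\square=W(\F)[[x_1,\dots,x_a]]/(r_1,\dots,r_b)$ with $a-b=n^2(1+[K:\Qp])$. By~\eqref{eq:dim}, the quotient by $p$ and the $f_j$ has dimension
\[ n^2+[K:\Qp]\,n(n-1)/2=(a+1)-(b+1+N). \]
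So the $r_j$, $p$ and lifts of the $f_j$ form a regular sequence in $W(\F)[[x_1,\dots,x_a]]$.
\end{proof}

\begin{thm}\label{thm:cover}
The stack $\cX_{\red}$ has a smooth cover by the underlying reduced schemes of local complete intersections of finite type over $\F_p$.
\end{thm}

\begin{proof}
Let $\Spf A\to\cX_{\F_p}$ be a smooth chart, with $A$ Noetherian and complete for the ideal $J$ of $\cX_{\red}$. Let $z$ be a closed point, with residue field $\F$ and representation $\rbar$. Choosing a basis of the Galois representation over $\widehat A_z$ gives a map $R\to\widehat A_z$ with $I\widehat A_z=J\widehat A_z$. So the images of the $f_j$ lie in $J\widehat A_z$, and generate an ideal containing $J^s\widehat A_z$ for some $s$.

The ring $A/J^{s+1}$ is of finite type over $\F_p$. By Artin approximation~\cite{Art}, it has an \'etale neighbourhood of $z$ containing elements $f'_1,\dots,f_N'$ which lie in $J$ and generate an ideal containing $J^s$. Lift this neighbourhood to a $J$-adically complete, $J$-adically \'etale $A$-algebra $A'$, and lift the $f'_j$. By Nakayama's lemma, $J^sA'\subset(f'_1,\dots,f'_N)\subset JA'$. So $A'/(f'_j)$ is of finite type over $\F_p$, and its reduction $A'/JA'$ is smooth over $\cX_{\red}$.

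The rings $\widehat A_z$ and $R$ are both versal at $\rbar$. They therefore become isomorphic, compatibly with $J$ and $I$, after adjoining formal variables. By Corollary~\ref{cor:regular}, $\widehat A_z$ is a complete intersection in which $J$ has height $N$. So $A'/(f'_j)$ is a local complete intersection near the chosen point above $z$. As the chart and $z$ vary, these neighbourhoods cover $\cX_{\red}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Put $R'=R/(f_1,\dots,f_N)$. This ring is Cohen--Macaulay, and $R'_{\red}=R/I$.

(1) The perfection of $R/I$ is the direct limit of $R'$ along Frobenius, and local cohomology commutes with direct limits. This proves the first claim. The second holds because $I$ is the radical of the ideal generated by a regular sequence of length $N$.

(2) On a local complete intersection of pure dimension $m$, the complex $\Q_\ell[m]$ is perverse \cite[Lem.~III.6.5]{KW}. Perversity is local in the smooth topology and is insensitive to nilpotents, so we conclude by Theorem~\ref{thm:cover}.

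(3) The spectrum of the Cohen--Macaulay local ring $R'$ is connected in codimension one~\cite{Har}. The morphism $\Spec R/I\to\cX_{\red}$ is flat. So the components of $\Spec R/I$ map onto the set of components of $\cX_{\red}$ through $\rbar$. If two of them meet in codimension one, then their images either coincide or meet in codimension one at $\rbar$.

(4) The ideal $IA$ has the same radical as an ideal generated by $N$ elements, so this follows from Krull's theorem.
\end{proof}

\begin{rem}
The $f_j$ depend on choices, while the $h_i$ depend only on $\gamma$. It would be interesting to define multiplicities for the components of $\cX_{\red}$ in the zero fibre of $h$, and to compare them with those in the Breuil--M\'ezard conjecture.
\end{rem}

\begin{thebibliography}{GKKSW}

\bibitem[Art69]{Art} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969).

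\bibitem[BLL26]{BLL} R.~Bartlett, B.~V. Le~Hung, and B.~Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A.~Dotto, arXiv:2604.17466.

\bibitem[BR22]{BR} L.~Berger and S.~Rozensztajn, \emph{Decompletion of cyclotomic perfectoid fields in positive characteristic}, Ann. H. Lebesgue \textbf{5} (2022).

\bibitem[BIP23]{BIP} G.~B\"ockle, A.~Iyengar, and V.~Pa\v{s}k\=unas, \emph{On local Galois deformation rings}, Forum Math. Pi \textbf{11} (2023).

\bibitem[CEGS22]{CEGS} A.~Caraiani, M.~Emerton, T.~Gee, and D.~Savitt, \emph{Local geometry of moduli stacks of two-dimensional Galois representations}, arXiv:2207.14337.

\bibitem[CC98]{CC98} F.~Cherbonnier and P.~Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. \textbf{133} (1998).

\bibitem[CC99]{CC99} F.~Cherbonnier and P.~Colmez, \emph{Th\'eorie d'Iwasawa des repr\'esentations $p$-adiques d'un corps local}, J. Amer. Math. Soc. \textbf{12} (1999).

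\bibitem[CD94]{CD} G.~Christol and B.~Dwork, \emph{Modules diff\'erentiels sur des couronnes}, Ann. Inst. Fourier \textbf{44} (1994).

\bibitem[Col08]{Col} P.~Colmez, \emph{Espaces vectoriels de dimension finie et repr\'esentations de de Rham}, Ast\'erisque \textbf{319} (2008).

\bibitem[DR80]{DR} B.~Dwork and P.~Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. \textbf{259} (1980).

\bibitem[EG23]{EG} M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215, Princeton University Press, 2023.

\bibitem[EGPZ26]{EGPZ} M.~Emerton, T.~Gee, L.~Pan, and X.~Zhu, \emph{Prescribed lifts of 2-dimensional representations}, arXiv:2606.25485.

\bibitem[Fon26]{Fong} H.~L. Fong, \emph{Higgs bundles on the Fargues--Fontaine curve}, arXiv:2606.06092.

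\bibitem[GKKSW]{GKKSW} A.~Guzman, K.~Kansal, I.~Kountouridis, B.~Savoie, and X.~Wang, \emph{Smoothness of components of the Emerton--Gee stack for $\GL_2$}, preprint, 2022.

\bibitem[Har62]{Har} R.~Hartshorne, \emph{Complete intersections and connectedness}, Amer. J. Math. \textbf{84} (1962).

\bibitem[Kan22]{Kan} K.~Kansal, \emph{Intersections of components of Emerton--Gee stack for $\GL_2$}, preprint, 2022.

\bibitem[KS24]{KS} K.~Kansal and B.~Savoie, \emph{Non-generic components of the Emerton--Gee stack for $\GL_2$}, preprint, 2024.

\bibitem[KL15]{KL} K.~S. Kedlaya and R.~Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque \textbf{371} (2015).

\bibitem[KW01]{KW} R.~Kiehl and R.~Weissauer, \emph{Weil conjectures, perverse sheaves and $\ell$-adic Fourier transform}, Springer, 2001.

\bibitem[LP01]{LP} Y.~Laszlo and C.~Pauly, \emph{On the Hitchin morphism in positive characteristic}, Int. Math. Res. Not. (2001), no.~3.

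\bibitem[LLLM23]{LLHLM} D.~Le, B.~V. Le~Hung, B.~Levin, and S.~Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. \textbf{231} (2023).

\bibitem[LMM23]{LMM} B.~V. Le~Hung, A.~M\'ezard, and S.~Morra, \emph{Local model theory for non-generic tame potentially Barsotti--Tate deformation rings}, preprint, 2023.

\bibitem[Maz89]{Maz} B.~Mazur, \emph{Deforming Galois representations}, in Galois groups over $\Q$, Springer, 1989.

\bibitem[Por22]{Por} G.~Porat, \emph{Overconvergence of \'etale $(\varphi,\Gamma)$-modules in families}, preprint, 2022.

\bibitem[Sen80]{Sen} S.~Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. \textbf{62} (1980).

\bibitem[Sor26]{Sor} R.~Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.

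\bibitem[Sta]{Stacks} The Stacks project authors, \emph{The Stacks project}.

\bibitem[Tat67]{Tate} J.~Tate, \emph{$p$-divisible groups}, in Proceedings of a conference on local fields (Driebergen, 1966), Springer, 1967.

\end{thebibliography}

\end{document}
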